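\documentclass[12pt]{amsart}
\usepackage[a4paper, total={156mm, 224mm}, centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\sO{\mathcal{O}}
\def\sX{\mathcal{X}}
\def\sB{\mathcal{B}}
\def\sW{\mathcal{W}}
\def\olQ{\overline{\Q}}
\def\oL{\overline{L}}
\def\Kab{K^{\mathrm{ab}}}
\def\an{\mathrm{an}}
\def\ur{\mathrm{ur}}
\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}
\def\Aut{\operatorname{Aut}}
\def\dist{\operatorname{dist}}

\title[The Bogomolov property for all nef heights]{The Bogomolov property over abelian extensions for all nef adelic heights}
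\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\oL$ be a nef adelic line bundle on a projective variety $X$ over a number field $K$, with $L$ ample. We prove that the positive values of $h_{\oL}$ on $X(\Kab)$ are bounded away from zero. We also prove that if small points of $X(\Kab)$ are Zariski dense and $X$ is normal, then $h_{\oL}$ is the pullback, by a finite morphism, of the canonical height of an exceptional endomorphism with complex multiplication. No group law or dynamical system is assumed, and there is no condition on ramification. The proof shows that unbounded wild ramification produces a globally defined $p$-divisible group of symmetries of the height. As an application, a non-torsion section of a non-isotrivial elliptic surface has only finitely many specializations of small height over $\Kab$.
\end{abstract}

\maketitle
\tableofcontents

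\section{Introduction}
\subsection{Main theorems}
Let $K\subseteq\olQ$ be a number field and $\Kab$ its maximal abelian extension. A nonnegative height has the \emph{Bogomolov property} over $\Kab$ if its positive values at $\Kab$-points do not accumulate at zero.

This property has been established one height at a time. For the Weil height it is due to Amoroso--Dvornicich and Amoroso--Zannier \cite{AD00,AZ00}, and for N\'eron--Tate heights to Baker--Silverman \cite{BS04}. Ferraguti--Pagano \cite{FP26} proved it for canonical heights of rational maps on $\P^1$, after work of Looper \cite{Loo21}. G.-R.~Zhang \cite{Zha26} proved it for the critical height on the moduli space of polynomials, and for marked points in one-parameter polynomial families. Each proof uses the group law or the dynamical system behind the height. Our first theorem shows that positivity alone is enough.

\begin{theorem}\label{thm:gap}
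Let $X$ be a projective variety over a number field $K$, and let $\oL$ be a nef adelic line bundle on $X$ with $L$ ample. For every $D\geq1$ there is $\epsilon>0$ such that every $x\in X(\olQ)$ with $[\Kab(x):\Kab]\leq D$ satisfies
\[
h_{\oL}(x)=0\quad\text{or}\quad h_{\oL}(x)\geq\epsilon .
\]
\end{theorem}

The existence of each height gap listed above is a special case. For the heights of \cite{Zha26}, use the line bundles constructed in \cite[Theorem~2.2 and \S~5]{Zha26}. Our constant $\epsilon$ is not effective.

The second theorem determines when there are many points of height zero. We use the terminology of Ji--Song--Xie \cite[Definition~1.4]{JSX26}. A polarized endomorphism $f$ of a normal projective variety $Y$ is \emph{exceptional} if, over $\olQ$, there are a torsor $P$ under a torus over an abelian variety $A$, and a morphism $\nu:P\to Y$, finite onto a dense open subset, such that $\nu\circ\psi=f^{\circ l}\circ\nu$ for some $l\geq1$. Here $\psi$ is a self-isogeny of $P$ which, for some $m\geq2$, induces an $m$-polarized isogeny of $A$ and the $m$-th power map of the torus. The map $f$ is \emph{exceptional with CM} if $A$ can be taken to have complex multiplication or to be a point.

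\begin{theorem}\label{thm:str}
Let $X$ be a normal geometrically integral projective variety of positive dimension over $K$, and let $\oL$ be a nef adelic line bundle on $X$ with $L$ ample. Suppose that $X(\Kab)$ contains a generic sequence whose heights tend to zero. Then there are a finite surjective morphism $\pi:X\to Y$ to a normal projective variety, and a polarized endomorphism $f$ of $Y$ which is exceptional with CM, such that
\[
h_{\oL}=\hat h_f\circ\pi .
\]
Here $\hat h_f$ is the canonical height of an ample $\Q$-line bundle polarizing $f$.
\end{theorem}

Conversely, if $f$ is exceptional with CM, then $Y$ contains such a sequence after a finite extension of $K$, by \cite[Theorem~1.6]{JSX26}.

The closest earlier result is \cite[Theorem~1.10]{JSX26}. It produces an exceptional endomorphism when the ramification indices of the sequence are bounded at each place outside a finite set. This hypothesis cannot be arranged by passing to a subsequence, as the roots of unity of order $n!$ show. The main work of this paper is to remove it.

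Call a subvariety of $X_{\olQ}$ of positive dimension a \emph{CM subvariety} for $\oL$ if its normalization satisfies the conclusion of Theorem~\ref{thm:str}. The two theorems combine as follows.

\begin{corollary}\label{cor:fin}
Let $X$ and $\oL$ be as in Theorem~\ref{thm:gap}. For all small $\epsilon>0$, the Zariski closure of $\{x\in X(\Kab):h_{\oL}(x)<\epsilon\}$ is a finite union of points of height zero and CM subvarieties. In particular, this set is finite if $X$ has no CM subvariety.
\end{corollary}

\subsection{Elliptic surfaces with one section}
A single archimedean place is often enough to exclude CM subvarieties. We give one instance.

\begin{theorem}\label{thm:ell}
Let $\mathcal E\to B$ be a non-isotrivial elliptic surface over a number field $K$, and let $P$ be a non-torsion section. Then there is $\epsilon>0$ such that only finitely many $t\in B(\Kab)$ with smooth fiber satisfy $\hat h_{\mathcal E_t}(P_t)<\epsilon$.
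\end{theorem}

\begin{example}
The section $(2,1)$ of $2(2-t)y^2=x(x-1)(x-t)$ is not torsion. So for every $K$, there are only finitely many $t\in\Kab$ for which the points of abscissa $2$ on the Legendre curve $y^2=x(x-1)(x-t)$ are torsion.
\end{example}

\subsection{Notation and conventions}
(1) Adelic line bundles on projective varieties, and their nefness, are as in \cite{Zha95,YZ17}. We write $h$ for $h_{\oL}$. The height of a tuple is the sum of the heights of its entries.

\smallskip

(2) A sequence is \emph{generic} in a variety if each proper closed subset contains finitely many of its terms. It is \emph{small} if its heights tend to zero.

\smallskip

(3) We write $G_K=\Gal(\olQ/K)$. Since $\Kab\subseteq K'^{\mathrm{ab}}$ for every finite extension $K'/K$, we may enlarge $K$ freely.

\smallskip

(4) Once a prime $p$ is fixed, $|\cdot|$ is the absolute value of $\C_p$ with $|p|=1/p$, and $\mu=\mu_{p^\infty}$. For $s\geq1$ we put $r_s=|\zeta-1|$, where $\zeta$ has order $p^s$. Thus $r_1=p^{-1/(p-1)}$, $r_s=r_{s+1}^p$, and $r_s\to1$. For $z\in\mu$ and $\lambda\in\Z_p^a$ we put $z^\lambda=(z^{\lambda_1},\ldots,z^{\lambda_a})$. Every element of $\mu^a$ has this form.

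\subsection{Strategy of the proof}
Let $(x_n)$ be a generic small sequence in $X(\Kab)$, and fix a place of good reduction with completion $\Q_p$. If the ramification of $K(x_n)$ there is bounded, one pairs $x_n$ with its Frobenius conjugate. By equidistribution, these pairs lie on a correspondence lifting Frobenius \cite[\S~6]{JSX26}. Such a correspondence multiplies heights by $p$, so $h(x_n)=0$.

If the ramification is unbounded, inertia gives correspondences that preserve the height and reduce to the diagonal. In \cite{FP26,Zha26} these are excluded by dynamical rigidity. In general they exist, as multiplication by $\mu$ on $\mathbb G_m$ shows. In that case one divides $x_n$ by a root of unity to lower its ramification \cite{AD00,AZ00}. We construct a substitute for this operation in three steps.

(1) We consider families of height-preserving correspondences indexed by $\mu$ that are interpolated by integral power series. At one place of the function field, such families are commuting group actions, much as for Serre--Tate coordinates. The key point is that, for families integral at every place above $p$, the group law is independent of the place. This uses the divisibility of $\mu$. We obtain through every point of $X(\olQ)$ a map $\mu^a\to X(\olQ)$, called a \emph{frame}, along which $h$ is constant.

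(2) We prove that a subgroup of bounded index in the wild inertia group moves $x_n$ within its frame. Otherwise, Sen's theorem lets us remove the motion along the frame, and the remaining motion converges to a family as in (1). That family already belongs to the frame, which is a contradiction.

(3) It follows that $x_n=\Psi(\gamma)$ for a frame $\Psi$ with bounded wild ramification. The point $\Psi(\gamma^p)$ has the same height as $x_n$, and one of its conjugates plays the role of the missing Frobenius conjugate.

This proves Theorem~\ref{thm:gap}. Applying the construction at two primes gives commuting endomorphisms of a finite quotient of $X$, and these are classified in \cite{JSX26}.

\subsection{The quasi-projective case}
Our proof uses projectivity. In particular, we do not treat the conjectures of \cite{Zha26} on moduli of rational maps. Theorem~\ref{thm:gap} suggests the following.

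\begin{conjecture}
Let $\oL$ be a nef adelic line bundle on a quasi-projective variety $U$ over $K$, in the sense of \cite{YZ26}, whose geometric part is big. Then all but finitely many terms of a generic small sequence in $U(\Kab)$ have height zero.
\end{conjecture}

\subsection*{Organization}
Section~\ref{sec:tube} collects the consequences of equidistribution. Section~\ref{sec:frame} carries out step (1), and \S~\ref{sec:inertia} carries out steps (2) and (3). The main theorems are proved in \S~\ref{sec:proof}, and Theorem~\ref{thm:ell} in \S~\ref{sec:ell}.

\section{Correspondences of height zero}\label{sec:tube}
In \S\S~\ref{sec:tube}--\ref{sec:inertia}, let $X$ and $\oL$ be as in Theorem~\ref{thm:str}. Put $d=\dim X$, and fix a generic small sequence $(x_n)$ in $X(\Kab)$. Replacing $\oL$ by a multiple, we assume that $X\subseteq\P^N_K$ and $L=\sO(1)$.

A place $v\mid p$ of $K$ is \emph{good} if $K_v=\Q_p$, $p>d+1$, the metric of $\oL$ at $v$ is the standard one, and the closure $\sX$ of $X$ in $\P^N$ over the local ring of $v$ has geometrically integral special fiber. All but finitely many places of degree one are good. Fix a good place $v$ and an embedding $\olQ\subseteq\C_p$ above it.

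\subsection{Closed tubes}
Analytic spaces are Berkovich spaces over $\C_p$. Let $Z\subseteq X^m$ be an integral subvariety over $K$. Its \emph{Shilov points} are the finitely many points of $Z^{\an}$ that reduce to generic points of the special fiber of its closure in $\sX^m$. The variety $X$ has one Shilov point, the \emph{Gauss point}. If the closure of $Z$ is finite and surjective over $\sX$, the Shilov points of $Z$ are the points above the Gauss point. We use two known results.

\smallskip

\noindent(E) \emph{Equidistribution} \cite[Theorem~3.1]{Yua08}, \cite{CL06}. The $G_K$-orbits of a generic small sequence in $Z$ converge to a probability measure on $Z^{\an}$ whose support is the set of Shilov points.

\smallskip

\noindent(H) \emph{Hodge index theorem} \cite{YZ17}. Let $\overline M$ and $\overline H$ be integrable adelic line bundles on a normal geometrically integral projective variety of dimension $k\geq1$. Suppose that $H$ is ample, that $\overline H\pm\overline M$ are nef, and that $\overline H-\overline N$ is nef for some $\overline N$ of positive degree on the base. If $M\cdot H^{k-1}=0$ and $\overline M^2\cdot\overline H^{k-1}=0$, then a multiple of $\overline M$ comes from the base.

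\smallskip

On $\P^N$ we use the ultrametric $\dist(x,y)=\max_{i,j}|x_iy_j-x_jy_i|/(\|x\|\|y\|)$. Let $x^{(e)}$ be obtained by raising the coordinates of $x$ to the power $e$. For $e\in\{1,p\}$ and $0<\delta<1$, the inequality $\dist(x^{(e)},y)\leq\delta$ defines a closed subset $T_e(\delta)$ of $(X\times X)^{\an}$. A sequence lies \emph{almost in} a set if the proportion of $G_K$-conjugates of its $n$-th term in that set tends to one.

The next proposition is a variant of \cite[\S~6]{JSX26} and \cite[Proposition~3.3]{Zha26}.

\begin{proposition}\label{prop:tube}
Let $Z\subseteq X\times X$ be an integral subvariety over $K$ of dimension $k\geq1$, with a generic small sequence lying almost in $T_e(\delta)$. Then $Z^{\an}\subseteq T_e(\delta)$, the closure of $Z$ in $\sX\times\sX$ is finite over both factors, and
\[
h(y)=e\,h(x)\quad\text{for all }(x,y)\in Z(\olQ).
\]
\end{proposition}
\begin{proof}
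By (E), the Shilov points of $Z$ lie in $T_e(\delta)$. The norms of the sections $x_i^ey_j-x_j^ey_i$ attain their maxima at Shilov points, so $Z^{\an}\subseteq T_e(\delta)$. Hence the reduced special fiber of the closure of $Z$ lies in the diagonal if $e=1$, and in the graph of Frobenius if $e=p$. Both projections are finite on the special fiber, so they are finite. The bundle $M=\pi_2^*L-e\pi_1^*L$ is trivial on the reduced special fiber, so it is numerically trivial on $Z$.

Pass to the normalization of a geometric component of $Z$, and put $\oL_1=e\pi_1^*\oL$ and $\oL_2=\pi_2^*\oL$. Nefness and Zhang's inequality \cite[Theorem~1.10]{Zha95} give $(\oL_1+\oL_2)^{k+1}=0$. So all mixed intersection numbers of $\oL_1$ and $\oL_2$ vanish. Now (H) applies to $\overline M=\oL_2-\oL_1$ and $\overline H=\oL_1+\oL_2+\overline N$. Thus $h(y)-e\,h(x)$ is constant, and the small sequence shows that the constant is zero.
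\end{proof}

\subsection{Finite quotients}
Let $R_\delta$ be the union of all integral subvarieties $Z\subseteq X\times X$ over $K$ of dimension $d$ such that $Z^{\an}\subseteq T_1(\delta)$ and $h(x)=h(y)$ on $Z(\olQ)$. As above, each such $Z$ is finite and surjective over both factors. A relation of this kind is built from Frobenius correspondences in \cite{JSX26}.

\begin{proposition}\label{prop:rel}
The union $R_\delta$ is finite, and it is an equivalence relation. If a small sequence $(x_n,y_n)$ lies almost in $T_1(\delta)$, then $(x_n,y_n)\in R_\delta$ for large $n$.
\end{proposition}
\begin{proof}
On each $Z$, the points above the $x_n$ provide a generic small sequence. If there were infinitely many $Z$, some component of the closure of their union would have dimension greater than $d$, and would contain a generic small sequence with all conjugates in $T_1(\delta)$. This contradicts Proposition~\ref{prop:tube}.

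The relation is reflexive and symmetric. Since $X$ is normal, every component of a fiber product $Z\times_XZ'$ has dimension $d$. Transitivity then follows from the ultrametric inequality. For the last assertion, any subsequence has a further subsequence that is generic in some subvariety, and Proposition~\ref{prop:tube} applies to it.
\end{proof}

Sending a point to its class, counted with multiplicities, defines a morphism from $X$ to a symmetric power of $X$. Let $X_\delta$ be the normalization of the image. Then $X\to X_\delta$ is finite, and its geometric fibers are the classes of $R_\delta$.

\section{A $p$-divisible group of symmetries}\label{sec:frame}
Let $E=K(X)$ and $E_\delta=K(X_\delta)\subseteq E$. The fields $E_\delta$ decrease as $\delta$ increases. Let $\Omega\supseteq\olQ$ be an algebraic closure of $E$. The Gauss point gives a discrete absolute value on $E$, whose valuation ring $O$ has uniformizer $p$. Let $\sW$ be the set of its extensions to $\Omega$. For $w\in\sW$, write $O_w$ for the valuation ring and $\mathfrak m_w$ for its maximal ideal.

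Let $\sB$ be the set of embeddings $\beta:E\to\Omega$ that are the identity on some $E_\delta$. These are the points of $X(\Omega)$ that are equivalent, under some $R_\delta$, to the generic point $\eta$ given by the inclusion. Since $R_\delta^{\an}\subseteq T_1(\delta)$,
\begin{equation}\label{eq:cong}
\beta f\equiv f\pmod{\mathfrak m_w}\qquad(\beta\in\sB,\ f\in O,\ w\in\sW).
\end{equation}
In particular $\beta$ is isometric. So each group $\Gal(\Omega/E_\delta)$ permutes both $\sB$ and $\sW$.

\subsection{Rigidity}
We first prove a form of the $p$-adic Rolle theorem in several variables.

\begin{lemma}\label{lem:rolle}
Let $K\subseteq E''\subseteq E'\subseteq E$ with $[E:E'']$ finite, and let $w\in\sW$. Let $\iota,\iota':E'\to\Omega$ be isometric $K$-embeddings that agree on $E''$. If $|\iota f-\iota'f|_w<r_1$ for all $f\in O'=O\cap E'$, then $\iota=\iota'$.
\end{lemma}
\begin{proof}
Choose $y_1,\ldots,y_d\in O'$ lifting a separating transcendence basis of the residue field. Then $E'/K(y)$ is unramified at the given valuation. So the derivations $\partial/\partial y_i$ preserve $O'$, and an embedding congruent to $\iota$ is determined by the images of the $y_i$.

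Choose algebraically independent $g_1,\ldots,g_d\in E''$. Since $O'$ is a discrete valuation ring, the $O'$-module spanned by the $\partial/\partial y_i$ has a basis $\partial_1,\ldots,\partial_d$ with $\partial_jg_i=0$ for $j>i$. Then $\partial_ig_i\neq0$. For $s_1,\ldots,s_d$ in the completion of $\Omega$ with $|s_i|<r_1$, put
\[
\iota_s(f)=\sum_{k_1,\ldots,k_d\geq0}\frac{s_1^{k_1}\cdots s_d^{k_d}}{k_1!\cdots k_d!}\,\iota\bigl(\partial_1^{k_1}\cdots\partial_d^{k_d}f\bigr).
\]
Since $|k!|\geq r_1^{k-1}$ for $k\geq1$, the series converges and defines an embedding congruent to $\iota$. The map $s\mapsto\iota_s(y)-\iota(y)$ is the sum of a linear isometry and a contraction on each polydisc of radius less than $r_1$. Hence $\iota'=\iota_s$ for some $s$.

Suppose that $s_1=\cdots=s_{i-1}=0$. Then $\iota_s(g_i)=\sum_ks_i^k\iota(\partial_i^kg_i)/k!$, and so
\[
0=|\iota'g_i-\iota g_i|_w=|s_i|\,|\partial_ig_i| .
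\]
Thus $s_i=0$, and $s=0$ by induction.
\end{proof}

A function $\mu^a\to\Omega$ is \emph{$w$-integral} if, on each $\mu_{p^s}^a$, it is given by a polynomial over $O_w$. It is \emph{negligible} if these polynomials can be taken over $\mathfrak m_w$. The $w$-integral functions on $\mu_{p^s}^a$ form the strictly henselian local ring $O_w[T_1,\ldots,T_a]/(T_i^{p^s}-1)$. Both notions are invariant under translations and automorphisms of $\mu^a$.

A map $\ell:\mu^a\to\sB$ is \emph{$w$-integral} if $t\mapsto\ell(t)f$ is $w$-integral for every $f\in O$. It suffices to check this for the coordinates of one standard affine chart meeting the special fiber. Two such maps $\ell,\ell'$ are \emph{congruent} if all the functions $t\mapsto\ell(t)f-\ell'(t)f$ are negligible.

\begin{lemma}\label{lem:unique}
Let $E'$ be $E$ or some $E_\delta$. Let $\ell,\ell':\mu\to\sB$ be $w$-integral and congruent. If $\ell(1)$ and $\ell'(1)$ agree on $E'$, then so do $\ell(z)$ and $\ell'(z)$ for all $z\in\mu$.
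\end{lemma}
\begin{proof}
Suppose that this holds for $z\in\mu_{p^s}$, and let $f\in O\cap E'$. On $\mu_{p^{s+1}}$, the function $\ell(z)f-\ell'(z)f$ is a polynomial over $\mathfrak m_w$ divisible by $z^{p^s}-1$. So its values have absolute value less than $r_1$. Apply Lemma~\ref{lem:rolle}.
\end{proof}

\subsection{The group law}
Fix $w\in\sW$. Let $F\subseteq\Omega$ be the inertia field of $w$ over $\olQ E$. Its valuation ring $O_F$ is the strict henselization of that of $\olQ E$, and its value group is that of $\olQ$. Let $J_w$ be the group of automorphisms of $\Omega$ that fix $\olQ$ and some $E_\delta$, preserve $w$, and act trivially on the residue field. Its elements that fix $E$ form $\Gal(\Omega/F)$.

By \eqref{eq:cong}, each $\beta\in\sB$ extends uniquely to a $\olQ$-linear isometric embedding $\beta_w:F\to\Omega$ inducing the inclusion of residue fields. Since $F$ is henselian with separably closed residue field, $\beta_w$ extends to an element of $J_w$.

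Let $\Lambda_w$ be the set of $w$-integral maps $\ell:\mu\to\sB$ with $\ell(1)=\eta$. If $\ell\in\Lambda_w$ and $\alpha\in J_w$, then $\alpha\circ\ell$ is $w$-integral and congruent to $\ell$. So for $E'=E$ or $E_\delta$, Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:par}
\alpha|_{E'}=\mathrm{id}\quad\Longrightarrow\quad\alpha\circ\ell(z)=\ell(z)\ \text{ on }E'\quad(z\in\mu).
\end{equation}

\begin{lemma}\label{lem:local}
For $\ell\in\Lambda_w$, the map $z\mapsto\ell(z)_w$ is a homomorphism $\mu\to\Aut(F)$. Any two of these homomorphisms commute. For $\ell_1,\ldots,\ell_a\in\Lambda_w$, the map $t\mapsto\ell_1(t_1)_w\cdots\ell_a(t_a)_w|_E$ is $w$-integral. In particular, $\Lambda_w$ is a $\Z_p$-module.
\end{lemma}
\begin{proof}
By \eqref{eq:par} with $E'=E$, we have $\ell(z)E\subseteq F$. So $\ell$ defines local homomorphisms $O\to O_F[T]/(T^{p^s}-1)$. The target is strictly henselian, so these extend to $O_F$. Hence $\ell(z)_wF\subseteq F$, and $z\mapsto\ell(z)_wf$ is given by polynomials over $O_F$ for each $f\in O_F$. Iterating gives the assertion on products. If $|f|_w<1$, this function is negligible, because $f=cf'$ with $c\in\olQ\cap\mathfrak m_w$ and $f'\in O_F$.

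Fix $z'\in\mu$ and $\ell'\in\Lambda_w$. The maps $z\mapsto\ell'(z')_w\circ\ell(z)$ and $z\mapsto\ell(z)_w\circ\ell'(z')$ are $w$-integral, congruent to $\ell$, and equal at $z=1$. They coincide by Lemma~\ref{lem:unique}. The same argument gives $\ell(z')_w\circ\ell(z)=\ell(z'z)$.
\end{proof}

Put $\Lambda=\bigcap_{w\in\sW}\Lambda_w$.

\begin{proposition}\label{prop:global}
The set $\Lambda$ is a submodule of every $\Lambda_w$, and its module structure does not depend on $w$. It is free of rank $a\leq d$.
\end{proposition}
\begin{proof}
Let $\ell,\ell'\in\Lambda$, $z'\in\mu$, and $w_1,w_2\in\sW$. Extend $\ell'(z')$ to $\alpha_i\in J_{w_i}$ for $i=1,2$, and choose $\delta$ such that $\ell'(z')$ fixes $E_\delta$. The automorphism $\alpha_1^{-1}\alpha_2$ fixes $E$ and permutes $\sW$. So $m=\alpha_1^{-1}\alpha_2\circ\ell$ belongs to $\Lambda$.

By \eqref{eq:par}, both $\alpha_1$ and $\alpha_2$ fix $\ell(z)E_\delta$ pointwise. So $m(z)$ and $\ell(z)$ agree on $E_\delta$ for all $z$. The difference $m-\ell$, formed in $\Lambda_{w_1}$, therefore takes values in the finite set of $E_\delta$-embeddings of $E$. Since $\mu$ is divisible, a homomorphism from $\mu$ with finite image is trivial. Thus $\alpha_1\circ\ell=\alpha_2\circ\ell$. It follows that the sum of $\ell$ and $\ell'$ is the same in every $\Lambda_w$, and so lies in $\Lambda$.

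The module $\Lambda$ is torsion-free and $p$-adically separated. If $\ell\in\Lambda$ is trivial on $\mu_p$, then the reduced polynomials giving it involve only powers of $T^p$, so $\ell\in p\Lambda$. Let $\ell_1,\ldots,\ell_a\in\Lambda$ be independent modulo $p$, and fix $w$. They define a faithful action of $\mu_p^a$ on $F$. By Kummer theory, there are $f_j\in F^\times$ on which $t\in\mu_p^a$ acts by $t_j$. After scaling by constants, the $f_j$ are units.

Let $\zeta$ have order $p$. The operators $D_i=(\ell_i(\zeta)_w-1)/(\zeta-1)$ induce derivations of the residue field of $F$ over $\overline{\mathbb F}_p$. We have $D_if_i=f_i$, and $D_if_j=0$ for $i\neq j$, so these derivations are linearly independent. Hence $a\leq d$, and $\Lambda$ is finitely generated by Nakayama's lemma.
\end{proof}

Fix a basis $\ell_1,\ldots,\ell_a$ of $\Lambda$; we allow $a=0$. The residue field of $F$ is separable over the function field of the special fiber. So the proof also shows that, for the coordinates $y_k$ of a standard chart meeting the special fiber and every $w\in\sW$,
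\begin{equation}\label{eq:minor}
\left(\frac{\ell_i(\zeta)y_k-y_k}{\zeta-1}\right)_{k,i}\quad\text{has an $a\times a$ minor in }O_w^\times .
\end{equation}
Define $\Phi:\mu^a\to\sB$ by $\Phi(z^\lambda)=(\sum_i\lambda_i\ell_i)(z)$. By Lemma~\ref{lem:local} and Proposition~\ref{prop:global}, it is well defined and $w$-integral for all $w$. The group $\Gal(\Omega/E)$ acts linearly on $\Lambda$ by composition, so
\begin{equation}\label{eq:lin}
\sigma\circ\Phi\in\Phi\circ\GL_a(\Z_p)\qquad(\sigma\in\Gal(\Omega/E)).
\end{equation}

\subsection{Frames}
Let $\widetilde X$ be the normalization of $X$ in $\Omega$, viewed as a scheme over $\olQ$. It is also the normalization of each $X_\delta$. Every $\beta\in\sB$ defines a morphism $\widetilde X\to X$. For $\tilde x\in\widetilde X(\olQ)$, put $\Phi_{\tilde x}(t)=\Phi(t)(\tilde x)$.

A \emph{frame} is a map $\Psi:\mu^a\to X(\olQ)$ of the form $\Phi_{\tilde x}\circ A$ with $A\in\GL_a(\Z_p)$. It is a frame \emph{at} the point $\Psi(1)$. For $\sigma\in G_K$, define $\sigma\Psi$ by
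\[
(\sigma\Psi)(\sigma t)=\sigma(\Psi(t)).
\]

\begin{proposition}\label{prop:frame}
\textup{(1)} The frames at a point $x$ form one orbit under $\GL_a(\Z_p)$. If $\Psi$ is a frame, then so are $\sigma\Psi$ for $\sigma\in G_K$, and $t\mapsto\Psi(ct)$ for $c\in\mu^a$.

\textup{(2)} In a standard chart containing the reduction of $\Psi(1)$, the coordinates of a frame $\Psi$ are given by unique power series in $\sO_{\C_p}[[T_1-1,\ldots,T_a-1]]$.

\textup{(3)} If $(\Psi(c),x')\in R_\delta$, then there is a frame $\Psi'$ with $\Psi'(c)=x'$ and $(\Psi(t),\Psi'(t))\in R_\delta$ for all $t\in\mu^a$.
\end{proposition}
\begin{proof}
(1) The group $\Gal(\Omega/\olQ E)$ is transitive on the fibers of $\widetilde X(\olQ)\to X(\olQ)$, and $\Gal(\Omega/E)$ surjects onto $G_K$. With \eqref{eq:lin}, this gives the first two assertions. For the third, extend $\Phi(c)$ to $\alpha\in J_w$. Then $\Phi(ct)=\alpha\circ\Phi(t)$, and $\alpha$ acts on $\widetilde X(\olQ)$.

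(2) Let $\Psi=\Phi_{\tilde x}$. Let $S$ be the local ring of $\sX$ at the reduction of $\Psi(1)$, and let $y$ be a coordinate of the chart. The closure of each $R_\delta$ is finite over $\sX$, with special fiber supported on the diagonal. So every $\Phi(t)y$ is integral over $S$.

Let $c$ be a coefficient of the reduced polynomial giving $t\mapsto\Phi(t)y$ on $\mu_{p^s}^a$. By Fourier inversion, $c$ is integral over the normal ring $S[1/p]$. Also $|c|_w\leq1$ for all $w\in\sW$. Hence the minimal polynomial of $c$ over $E$ has coefficients in $S[1/p]\cap O$. This ring is $S$, since $pS$ is prime. Thus $|c(\tilde x)|\leq1$. Finally,
\[
\varprojlim_s\sO_{\C_p}[T_1,\ldots,T_a]/(T_i^{p^s}-1)=\sO_{\C_p}[[T_1-1,\ldots,T_a-1]].
\]

(3) By (1), we may assume that $c=1$ and $\Psi=\Phi_{\tilde x}$. There is an $E_\delta$-embedding $\beta\in\sB$ with $\beta(\tilde x)=x'$. Extend it to $\alpha\in J_w$, and put $\Psi'(t)=(\alpha\circ\Phi(t))(\tilde x)$. This is a frame at $x'$. By \eqref{eq:par}, $\Psi$ and $\Psi'$ have the same composite with $X\to X_\delta$.
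\end{proof}

Write $[x]$ for the image of a frame at $x$. These sets partition $X(\olQ)$, they are permuted by $G_K$, and $h$ is constant on each of them.

\section{Inertia and Frobenius}\label{sec:inertia}
Let $I\subseteq G_K$ be the inertia group of $\olQ\subseteq\C_p$. It acts on a frame through the coefficients of its power series. Let $I_1$ be the wild inertia group, and let $I_b\subseteq I_1$ be the subgroup fixing $\mu_{p^b}$. The cyclotomic character identifies $I_b/I_e$ with the cyclic group $(1+p^b\Z_p)/(1+p^e\Z_p)$ for $e\geq b\geq1$.

\subsection{Nondegenerate frames}
Let $\kappa(x)\leq1$ be the largest absolute value of an $a\times a$ minor of the Jacobian matrix at $T=1$ of a frame at $x$. We put $\kappa=1$ if $a=0$. The number $\kappa(x)$ does not depend on the frame or the chart, and it is invariant under $I$.

The Jacobian matrix is congruent, modulo $\zeta-1$, to the specialization of the matrix in \eqref{eq:minor}. Apply (E) to the restrictions to $\mu_p^a$ of the frames $\Phi_{\tilde x_n}$, where $\tilde x_n$ lies above $x_n$. They are generic and small in the closure of the point $(\Phi(t))_{t\in\mu_p^a}$, whose Shilov points are given by the $w\in\sW$. By \eqref{eq:minor}, for every $\rho<1$,
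\begin{equation}\label{eq:kappa}
\text{the Haar measure of }\{\theta\in G_K:\kappa(\theta x_n)>\rho\}\text{ tends to }1 .
\end{equation}
Let $\Psi$ be a frame at $x$, and let $c\in\mu^a$ have order $p^s$. Comparing the linear term of $\Psi$ with the others gives
\begin{equation}\label{eq:sep}
\kappa(x)>r_s\quad\Longrightarrow\quad\dist(x,\Psi(c))\geq\kappa(x)\,r_s .
\end{equation}

\begin{lemma}\label{lem:sen}
Let $\Psi$ be a frame at $x$, with $\kappa(x)>0$. Then $\Psi$ is fixed by an open subgroup of $I$, and by every element of $I_1$ that fixes $x$.
\end{lemma}
\begin{proof}
Let $\xi$ be an invertible $a\times a$ submatrix of the Jacobian matrix. If $\sigma\in I$ fixes $x$, then $\sigma\Psi=\Psi\circ A_\sigma$ with $A_\sigma=\xi^{-1}\sigma(\xi)\in\GL_a(\Z_p)$. So $\sigma\mapsto A_\sigma$ is a continuous $p$-adic representation that becomes trivial as a semilinear representation over $\C_p$. By Sen's theorem \cite[Corollary to Theorem~11]{Sen80}, inertia has finite image in such a representation. Since $p>a+1$, the group $\GL_a(\Z_p)$ has no element of order $p$. So wild inertia has trivial image.
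\end{proof}

Two frames are \emph{$\delta$-close} if their values at each $t\in\mu^a$ are at distance at most $\delta$.

\begin{lemma}\label{lem:close}
For every $\delta<1$ there is $\rho<1$ with the following property. If two $\delta$-close frames take the same value $x$ at some point of $\mu^a$, and $\kappa(x)>\rho$, then they are equal.
\end{lemma}
\begin{proof}
Choose $s$ with $r_s^2>\delta$, and put $\rho=r_s$. After a translation, the two frames are frames $\Psi$ and $\Psi\circ A$ at $x$. By Lemma~\ref{lem:sen} and the Ax--Sen--Tate theorem, their coefficients lie in a discretely valued field. Let $\phi(T)$ be an integral power series in $T-1$ over such a field. By Weierstrass preparation, $|\phi(z)|$ tends to the largest absolute value of a coefficient of $\phi$ as the order of $z\in\mu$ tends to infinity.

Apply this to $\Psi(T^{A\lambda})-\Psi(T^\lambda)$ for $\lambda\in\Z_p^a$. Its linear coefficient gives $\kappa(x)|A\lambda-\lambda|\leq\delta$. So $A\equiv1\pmod p$.

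Suppose that $A\lambda\neq\lambda$ for some $\lambda$. Then the vectors $\lambda_m=A^{p^m}\lambda-\lambda$ are nonzero and tend to zero. Choose $z_m\in\mu$ such that $z_m^{\lambda_m}$ has order $p^s$. The order of $z_m$ tends to infinity. Applying the first paragraph to the Jacobian minors of $\Psi$ along $T^\lambda$, we get $\kappa(\Psi(z_m^\lambda))>r_s$ for large $m$. By \eqref{eq:sep}, the frames $\Psi$ and $\Psi\circ A^{p^m}$ are then at distance greater than $\delta$ at $z_m^\lambda$. But they are $\delta$-close by the ultrametric inequality. Hence $A=1$.
\end{proof}

\subsection{Removing the motion along a frame}
Let $x\in X(\Kab)$. By the local Kronecker--Weber theorem, $x$ is defined over $\Q_p^{\ur}(\mu_{p^e})$ for some $e\geq1$, so $I_e$ fixes $x$. Let $b(x)$ be the least $b\geq1$ such that $I_bx\subseteq[x]$. It is constant on the $G_K$-orbit of $x$, because $K(x)/K$ is abelian.

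\begin{lemma}\label{lem:desc}
Let $x\in X(\Kab)$ with $\kappa(x)>r_1$, and put $b=b(x)$. There are a frame $\Psi$ and $\gamma\in\mu^a$ such that
\begin{equation}\label{eq:orbit}
\sigma x=\Psi(\sigma\gamma)\qquad(\sigma\in I_b).
\end{equation}
Any frame satisfying \eqref{eq:orbit} for some $\gamma$ is fixed by $I_b$.
\end{lemma}
\begin{proof}
Let $\Psi_1$ be any frame at $x$. Let $H$ be the group of affine maps $M(t)=c\,A(t)$ of $\mu^a$ with $\Psi_1\circ M=\Psi_1$. Such a map permutes a finite group $\mu_{p^k}^a$, so some power of it fixes $1$. That power is the identity, since the Jacobian matrix is injective. Thus $H$ is a torsion group. It contains no nontrivial translation, by \eqref{eq:sep} with $s=1$.

Let $\sigma\in I_b$. By Proposition~\ref{prop:frame}(1), $\sigma\Psi_1=\Psi_1\circ M$ for an affine map $M$. Let $A$ be its linear part. For large $k$, the element $\sigma^{p^k}$ fixes $x$, and hence fixes $\Psi_1$ by Lemma~\ref{lem:sen}. So $A^{p^k}$ is the linear part of an element of $H$. Then $A$ has finite order, necessarily prime to $p$, and $A$ is itself the linear part of an element of $H$. We conclude that there is a unique $c_\sigma\in\mu^a$ with
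\[
(\sigma\Psi_1)(t)=\Psi_1(c_\sigma t).
\]
By uniqueness, $c_{\sigma\tau}=c_\sigma\,\sigma(c_\tau)$. Also $c_\sigma=1$ for $\sigma\in I_e$, if $e\geq b$ is large.

Let $\tau\in I_b$ act on $\mu$ by $1+p^b$, and choose $\gamma$ with $\gamma^{p^b}=c_\tau$. Then $c_\sigma=\sigma\gamma/\gamma$ for all powers $\sigma$ of $\tau$. Taking $\sigma=\tau^{p^{e-b}}$ shows that $\gamma\in\mu_{p^e}^a$, so the formula holds on all of $I_b$. The frame $\Psi(t)=\Psi_1(t/\gamma)$ is then fixed by $I_b$ and satisfies \eqref{eq:orbit}.

Now let $(\Psi',\gamma')$ be any solution of \eqref{eq:orbit}. Apply the above to $\Psi_1(t)=\Psi'(\gamma't)$. Then
\[
\Psi_1(\sigma\gamma'/\gamma')=\sigma x=\Psi_1(\sigma\gamma/\gamma)\qquad(\sigma\in I_b).
\]
If $\gamma'/\gamma$ is not fixed by $I_b$, we can choose $\sigma$ so that the ratio of the two arguments has order $p$. This contradicts \eqref{eq:sep} at $\sigma x$. So $\Psi'(t)=\Psi(t\gamma/\gamma')$ is fixed by $I_b$.
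\end{proof}

Since $G_K$ acts on $x$ and on $\gamma$ through an abelian quotient, \eqref{eq:orbit} implies
\begin{equation}\label{eq:orbit2}
\sigma\theta x=(\theta\Psi)(\sigma\theta\gamma)\qquad(\sigma\in I_b,\ \theta\in G_K).
\end{equation}

Let $\omega$ be a root of unity of order $p^b$. For $z\in\mu_{p^{b-1}}$, choose $\sigma_z\in I_1$ with $\sigma_z\omega=z\omega$, and take $\sigma_1=1$. For $1\leq s<b$, the $\sigma_z$ with $z\in\mu_{p^s}$ represent $I_{b-s}/I_b$.

\begin{lemma}\label{lem:interp}
Let $1\leq s<b$, and let $c\in\sO_{\C_p}$ be fixed by $I_b$. Then $|\sigma_zc-c|\leq r_{s+1}$ for $z\in\mu_{p^s}$. Moreover, the function $z\mapsto\sigma_zc$ on $\mu_{p^s}$ is a polynomial of degree less than $p^s$ whose coefficients have absolute value at most $r_b^{-p^s}$.
\end{lemma}
\begin{proof}
The fixed field of $I_b$ is the completion of the maximal tame extension of $\Q_p(\omega)$. By continuity, we may assume that $c\in\Z_p^{\ur}[\varpi]$, where $\varpi^m=\omega-1$ and $p\nmid m$. We have
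\[
\sigma_z\varpi=\varpi\left(1+\omega\,\frac{z-1}{\omega-1}\right)^{1/m},
\]
with the root given by the binomial series. So $\sigma_zc$ is an integral power series in $(z-1)/(\omega-1)$. This gives $|\sigma_zc-c|\leq r_s/r_b\leq r_{s+1}$. It also bounds the divided differences of order $k$ by $r_b^{-k}$. Now use Newton's interpolation formula.
\end{proof}

\begin{proposition}\label{prop:bounded}
The integers $b(x_n)$ are bounded.
\end{proposition}
\begin{proof}
Suppose that $b(x_n)\to\infty$ along a subsequence. By \eqref{eq:kappa}, we may replace the $x_n$ by conjugates so that $\kappa(x_n)\to1$. We drop the index $n$. Take $b$, $\Psi$ and $\gamma$ as in Lemma~\ref{lem:desc}, and put
\[
u_z=(\sigma_z\Psi)(\gamma)\qquad(z\in\mu_{p^{b-1}}).
\]
Then $u_1=x$. Since $\sigma_zx=(\sigma_z\Psi)(\sigma_z\gamma)$, we also have
\begin{equation}\label{eq:leaf}
[u_z]=[\sigma_zx],\qquad h(u_z)=h(x).
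\end{equation}

Fix $s\geq1$, and put $\delta=r_{s+1}$. Take $\rho\geq r_1$ as in Lemma~\ref{lem:close}. Call $\theta\in G_K$ \emph{admissible} if $\kappa(\theta x)>\rho$. The admissible elements have measure tending to one, and they include $1$ for large $n$. If $\theta$ is admissible, then $\theta\Psi$ is fixed by $I_b$, by \eqref{eq:orbit2} and Lemma~\ref{lem:desc}. By Lemma~\ref{lem:interp}, the frames $\sigma_z\theta\Psi$ and $\theta\Psi$ are then $\delta$-close for $z\in\mu_{p^s}$.

\medskip

\noindent\textbf{Step 1.} We claim that for large $n$,
\begin{equation}\label{eq:comm}
\theta\sigma_z\Psi=\sigma_z\theta\Psi\qquad(z\in\mu_{p^s},\ \theta\text{ admissible}).
\end{equation}
Fix $z$ and write $\sigma=\sigma_z$. The conjugate of the pair $(\Psi(\sigma\gamma),\sigma x)$ by $\theta$ consists of the values of $\theta\Psi$ and $\sigma\theta\Psi$ at $\sigma\theta\gamma$. So these pairs lie almost in $T_1(\delta)$. They are small and their second entries are generic, so they lie in $R_\delta$ for large $n$, by Proposition~\ref{prop:rel}.

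Proposition~\ref{prop:frame}(3) now gives a frame $\Psi'$ with $\Psi'(\sigma\gamma)=\sigma x$ and $(\Psi(t),\Psi'(t))\in R_\delta$ for all $t$. Since $R_\delta$ is defined over $K$, the frame $\theta\Psi'$ is $\delta$-close to $\theta\Psi$ for every $\theta$. If $\theta$ is admissible, then $\theta\Psi'$ and $\sigma\theta\Psi$ are $\delta$-close, and both take the value $\sigma\theta x$ at $\sigma\theta\gamma$. So $\theta\Psi'=\sigma\theta\Psi$ by Lemma~\ref{lem:close}. Taking $\theta=1$ gives $\Psi'=\sigma\Psi$, and \eqref{eq:comm} follows. Evaluating at $\gamma$ also gives $(x,u_z)\in R_\delta$.

\medskip

\noindent\textbf{Step 2.} By \eqref{eq:comm}, we have $\theta u_z=(\sigma_z\theta\Psi)(\theta\gamma)$ for admissible $\theta$. So an affine coordinate of $\theta u_z$ has the form
\[
\sum_k\sigma_z(c_k)\,(\theta\gamma-1)^k,
\]
where $k$ runs over multi-indices, and the $c_k\in\sO_{\C_p}$ are fixed by $I_b$ and independent of $z$. By Lemma~\ref{lem:interp}, this function of $z\in\mu_{p^s}$ is a polynomial of degree less than $p^s$ with coefficients bounded by $r_b^{-p^s}$. This bound tends to $1$ as $n\to\infty$.

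\medskip

\noindent\textbf{Step 3.} Pass to a diagonal subsequence so that, for every $s$, the tuples $(u_z)_{z\in\mu_{p^s}}$ are eventually generic in an integral subvariety $Z_s\subseteq X^{p^s}$ over $K$. They are small by \eqref{eq:leaf}. By Step 1, each pair $(u_1,u_z)$ lies in $R_{r_{s+1}}$. So the closure of $Z_s$ is finite and surjective over $\sX$ through the entry $u_1$. The points of $Z_s(\Omega)$ above $\eta$ form a nonempty finite set of maps $\mu_{p^s}\to\sB$.

Each of these points, together with any $w\in\sW$, comes from a Shilov point of $Z_s$. For each $\epsilon>0$, consider the tuples that, in some standard chart, have integral coordinates whose interpolation coefficients are bounded by $1+\epsilon$. They form a closed set. By Step 2 and (E), it contains every Shilov point. Hence all the above maps $\mu_{p^s}\to\sB$ are $w$-integral for all $w$.

The projections $Z_{s+1}\to Z_s$ make these finite sets an inverse system. An element of its limit is some $\ell\in\Lambda$ whose restriction to $\mu_p$ is a generic point of $Z_1$. Since $\ell(z)=\Phi(z^\lambda)$ for some $\lambda$, the entries of any point of $Z_1(\olQ)$ are values of a single frame. So $u_z\in[x]$ for $z\in\mu_p$ and large $n$. By \eqref{eq:leaf}, this gives $I_{b-1}x\subseteq[x]$, contrary to the minimality of $b$.
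\end{proof}

\subsection{The Frobenius correspondence}
\begin{theorem}\label{thm:frob}
For every good place $v\mid p$, there are $\delta<1$ and an integral subvariety $C\subseteq X\times X$ over $K$, finite and surjective over both factors, such that
\[
C^{\an}\subseteq T_p(\delta)\quad\text{and}\quad h(y)=p\,h(x)\ \text{ on }C(\olQ).
\]
Moreover, $h(x_n)=0$ for infinitely many $n$.
\end{theorem}
\begin{proof}
After passing to conjugates and a subsequence, we may assume that $\kappa(x_n)>r_1$ and, by Proposition~\ref{prop:bounded}, that $b=b(x_n)$ is constant. Let $x=x_n$, and take $\Psi$ and $\gamma$ as in \eqref{eq:orbit}. Put $y=\Psi(\gamma^p)$, so that $h(y)=h(x)$. Let $\varphi$ be an element of the decomposition group that fixes $\mu$ and induces Frobenius on $\Q_p^{\ur}$. We claim that
\begin{equation}\label{eq:frob}
\dist(x^{(p)},\varphi y)\leq r_b .
\end{equation}

Choose $\zeta$ of order $p^e$, with $e\geq b$, such that $x$ is defined over $\Q_p^{\ur}(\zeta)$ and $\gamma=\zeta^\lambda$. An integral affine coordinate of $x$ can be written as $G(\zeta)$ with $G\in\Z_p^{\ur}[T]$. On $\mu_{p^e}$, the same coordinate of $\Psi(T^\lambda)$ is a polynomial $Q\in\sO_{\C_p}[T]$.

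By \eqref{eq:orbit}, $G$ and $Q$ agree at all $\sigma\zeta$ with $\sigma\in I_b$. These are the roots of $T^{p^{e-b}}-\omega$, where $\omega=\zeta^{p^{e-b}}$ has order $p^b$. So this polynomial divides $G-Q$, and
\[
|G(\zeta^p)-Q(\zeta^p)|\leq|\omega^p-\omega|=r_b .
\]
Since $\varphi(G(\zeta^p))\equiv G(\zeta)^p\pmod p$, we obtain \eqref{eq:frob}.

Only \eqref{eq:orbit} was used, so \eqref{eq:orbit2} shows that \eqref{eq:frob} holds for every conjugate of $(x,y)$. For $\theta\in G_K$, put $\theta'=\varphi^{-1}\theta\varphi$. Then $\theta'x=\theta x$, so $(\theta x,\theta\varphi y)=(\theta'x,\varphi\theta'y)$. Thus all conjugates of $(x,\varphi y)$ lie in $T_p(r_b)$.

Pass to a subsequence along which these pairs are generic in a subvariety $C$, and apply Proposition~\ref{prop:tube}. It gives the stated properties of $C$. It also gives $h(x)=h(\varphi y)=p\,h(x)$, so $h(x)=0$.
\end{proof}

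\section{Proof of the main theorems}\label{sec:proof}
\subsection{The height gap}
We use the descent of nef adelic line bundles along finite quotients by the norm, as in the proof of \cite[Theorem~2.2]{Zha26}. For normal $X$, it shows that a multiple of the function $\sum_i[x_i]\mapsto\sum_ih(x_i)$ on a symmetric power $X^D/\mathfrak S_D$ is the height of a nef adelic line bundle with ample underlying bundle.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume that $X$ is normal and geometrically integral, after increasing $K$ and $D$. Suppose that there are points $x_n$ of degree at most $D$ over $\Kab$ with $0<h(x_n)\to0$. We may assume that they all have degree exactly $D$. The conjugates of $x_n$ over $\Kab$ define a $\Kab$-point of $X^D/\mathfrak S_D$ of height $D\,h(x_n)$. So we may assume that $D=1$.

A subsequence is generic in a subvariety of positive dimension. Enlarge $K$ so that this subvariety is geometrically integral, and replace $X$ by its normalization. For large $n$, the point $x_n$ lifts uniquely, so it remains a $\Kab$-point. Theorem~\ref{thm:frob} gives $h(x_n)=0$ for some $n$, a contradiction.
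\end{proof}

\subsection{Exceptional endomorphisms}
\begin{lemma}\label{lem:cm}
Let $A\neq0$ be an abelian variety over $K$ with a Zariski dense set of torsion points of bounded degree over $\Kab$. Then $A$ has complex multiplication.
\end{lemma}
\begin{proof}
Take a generic sequence of such points, each with exactly $D$ conjugates over $\Kab$, and list the conjugates as points of $A^D$. By Raynaud's theorem \cite{Ray83}, a subvariety of an abelian variety with dense torsion points is a torsion coset. So a subsequence is generic in a torsion coset $B\subseteq A^D$, which projects onto $A$. Enlarge $K$ so that $B$ and all endomorphisms of $A$ are defined over $K$.

Apply Theorem~\ref{thm:frob} to the normalization of the image of $B$ in $A^D/\mathfrak S_D$, with the N\'eron--Tate height. For all but finitely many places $v$ of degree one, we get a correspondence $C$. Let $C'\subseteq B\times A^D$ be the preimage of its image in $(A^D/\mathfrak S_D)^2$. Then $C'\to B$ is finite, and the points above torsion points have height zero. So the components of $C'$ of dimension $\dim B$ are torsion cosets.

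The reduction of $C'$ contains the graph of Frobenius on the reduction of $B$. Hence one of these cosets reduces to this graph. It defines a homomorphism, up to isogeny, from the abelian variety underlying $B$ to $A^D$ which lifts Frobenius. Compose it with the projection to $A$, and with a section up to isogeny of $B\to A$. We see that Frobenius at $v$ lifts to $\operatorname{End}(A)\otimes\Q$.

So, for a fixed prime $l$, the Frobenius elements at a set of places of density one are central in the image of $G_K$ on the Tate module $V_l(A)$. By the Chebotarev density theorem, this image is abelian. By Faltings' theorem, $A$ has complex multiplication; see \cite[Theorem~1.8]{JSX26}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:str}]
We descend Frobenius correspondences to finite quotients, following the idea of \cite[\S~6]{JSX26}.

Take a good place above $p$, and let $C$ and $\delta\geq1/p$ be as in Theorem~\ref{thm:frob}. Let $C'$ be any correspondence with the same properties. Consider the pairs $(y,y')$ such that $(x,y)\in C$ and $(x',y')\in C'$ for some $(x,x')\in R_\delta$. They form a closed set of pure dimension $d$, contained in $T_1(\delta)$, on which $h(y)=h(y')$. So they lie in $R_\delta$. Since $X_\delta$ is normal, $C$ induces a finite endomorphism $f_1$ of $X_\delta$, and $C'$ induces the same one.

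The function $h$ descends to a function $h_1$ on $X_\delta(\olQ)$. It is a Weil height for a rational multiple $L_1$ of the norm of $L$, which is ample. We have $h_1\circ f_1=p\,h_1$. A line bundle whose height is bounded is torsion \cite[\S\S~2.9, 3.11]{Ser97}, so $f_1^*L_1=pL_1$ as $\Q$-line bundles. Thus $f_1$ is polarized and $h_1$ is its canonical height. In particular, $h_1$ comes from a nef adelic line bundle \cite{Zha95}.

Repeat the construction for $(X_\delta,h_1)$, at a good place above a prime $q\neq p$ where $f_1$ extends to the model. We obtain a correspondence $C_q$, a finite quotient $X_\delta\to Y$, and a polarized endomorphism $g$ of $Y$ with polarization degree $q$.

The map $f_1\times f_1$ preserves the diagonal and Frobenius tubes at $q$ of any radius at least $1/q$. It multiplies the heights of both entries by $p$. So it preserves the relation defining $Y$, and $f_1$ descends to an endomorphism $f$ of $Y$. As before, $f$ is polarized, with polarization degree $p$, and $h=\hat h_f\circ\pi$ for the composite $\pi:X\to Y$. Moreover $(f_1\times f_1)(C_q)$ has the same properties as $C_q$, so it also induces $g$. This says that $f\circ g=g\circ f$.

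By \cite[Theorem~1.5]{JSX26}, commuting polarized endomorphisms of a normal projective variety with multiplicatively independent polarization degrees are exceptional. So $f$ is exceptional. Let $\nu:P\to Y$ and $P\to A$ be as in the definition, and enlarge $K$ so that these data are defined over $K$.

By Theorem~\ref{thm:gap}, the points $\pi(x_n)$ are preperiodic for large $n$. Since $\nu$ has finite fibers, their lifts to $P$ are preperiodic, generic, and of bounded degree over $\Kab$. Their images in $A$ are preperiodic for a polarized isogeny, so they are torsion. By Lemma~\ref{lem:cm}, $A$ has complex multiplication or is a point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fin}]
For small $\epsilon$, all points of the set have height zero, by Theorem~\ref{thm:gap}. Apply Theorem~\ref{thm:str} to the normalization of each geometric component of positive dimension of its closure.
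\end{proof}

\section{Specializations of a section}\label{sec:ell}
\begin{proof}[Proof of Theorem~\ref{thm:ell}]
By DeMarco--Mavraki \cite[Theorem~1.1 and Proposition~4.3]{DM20}, the function $t\mapsto\hat h_{\mathcal E_t}(P_t)$ is the height of an ample $\Q$-line bundle on the projective curve $B$ with a continuous semipositive adelic metric. This height is nonnegative at all points of $B(\olQ)$, so the bundle is nef. At an archimedean place, its curvature $\omega_P$ is a nonzero measure without atoms. Outside a finite set, it is the Laplacian of the local N\'eron function of $P_t$, so it is real-analytic there.

Suppose that the theorem fails. By Theorem~\ref{thm:str} and equidistribution, $\omega_P$ is proportional to the pullback of the equilibrium measure of an exceptional endomorphism of a curve. The torsor covering this curve is $\mathbb G_m$ or an elliptic curve. In the first case, $\omega_P$ is supported on finitely many real-analytic arcs, which is impossible. In the second case, the pullback of $\omega_P$ to a finite cover of $B$ is the pullback of Haar measure on the elliptic curve, so it is smooth everywhere.

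The $j$-invariant has a pole on this cover. On a ramified disc around that pole, with a suitable coordinate $s$, the fibers are $\C^\times/s^{m\Z}$ for some $m\geq1$. The section is given by $s^ke^{u(s)}$, with $k\in\Z$ and $u$ holomorphic. By the formula for the N\'eron function on a Tate curve, $\omega_P$ is a constant multiple, on the punctured disc, of the Laplacian of
\[
\frac{(k\log|s|+\operatorname{Re}u)^2}{\log(1/|s|)} .
\]
This differs by a harmonic function from $\Theta=(\operatorname{Re}u)^2/\log(1/|s|)$.

The function $\Theta$ is bounded and its Laplacian extends smoothly across $0$, so $\Theta$ extends smoothly. Since $\omega_P$ is real-analytic and nonzero, $\operatorname{Re}u$ does not vanish identically. Along a general ray, $\Theta$ is therefore asymptotic to $c\,|s|^{2i}/\log(1/|s|)$ with $c>0$ and an integer $i\geq0$. No smooth function has this asymptotic behavior, a contradiction.
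\end{proof}

\begin{thebibliography}{JSX26}

\bibitem[AD00]{AD00} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem[AZ00]{AZ00} F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

\bibitem[BS04]{BS04} M.~Baker and J.~H. Silverman, \emph{A lower bound for the canonical height on abelian varieties over abelian extensions}, Math. Res. Lett. \textbf{11} (2004), 377--396.

\bibitem[CL06]{CL06} A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. \textbf{595} (2006), 215--235.

\bibitem[DM20]{DM20} L.~DeMarco and N.~M. Mavraki, \emph{Variation of canonical height and equidistribution}, Amer. J. Math. \textbf{142} (2020), 443--473.

\bibitem[FP26]{FP26} A.~Ferraguti and C.~Pagano, \emph{$K^{\mathrm{ab}}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

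\bibitem[JSX26]{JSX26} Z.~Ji, J.~Song, and J.~Xie, \emph{Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem[Loo21]{Loo21} N.~R. Looper, \emph{A Bogomolov property for the canonical height of maps with superattracting periodic points}, preprint, 2021.

\bibitem[Ray83]{Ray83} M.~Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, Arithmetic and geometry, Vol.~I, Progr. Math. \textbf{35}, Birkh\"auser, 1983, 327--352.

\bibitem[Sen80]{Sen80} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980), 89--116.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Yua08]{Yua08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

\bibitem[YZ17]{YZ17} X.~Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

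\bibitem[YZ26]{YZ26} X.~Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, Princeton University Press, 2026.

\bibitem[Zha26]{Zha26} G.-R. Zhang, \emph{A Bogomolov property for moduli spaces of polynomials over abelian extensions}, arXiv:2610.06382.

\bibitem[Zha95]{Zha95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
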